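\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pm}{{\cal P}^-}
\newcommand{\Pp}{{\cal P}^+}
\def\QED{\begin{flushright} QED \end{flushright}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{A note on the Krylov--Safonov theorem for parabolic equations with nonlinear growth in the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This note deals with the fully nonlinear parabolic equation
\begin{equation}\label{Eq}
u_t=F(x,t,Du,D^2u)\qquad\mbox{in an open subset of }\R^N\times\R,
\end{equation}
about which we only assume a growth condition. For a symmetric matrix $X$, let $X^+$ be the positive part of its largest eigenvalue and let $X^-=(-X)^+$. Given
\begin{equation}\label{Hyp0}
m>0,\qquad \sigma>-m,\qquad 0<\lambda\leq\Lambda,\qquad \mu\geq0,
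\end{equation}
we require that
\begin{equation}\label{Hyp1}
\Pm(p,X)-\mu\;\leq\;F(x,t,p,X)\;\leq\;\Pp(p,X)+\mu\qquad\mbox{whenever }p\neq0,
\end{equation}
where
$$
\Pm(p,X)=|p|^\sigma\left(\lambda(X^+)^m-\Lambda(X^-)^m\right),\qquad \Pp(p,X)=-\Pm(-p,-X).
$$
The model case is the doubly nonlinear equation
\begin{equation}\label{Model}
|u_t|^{1/m}\,{\rm sign}(u_t)=|Du|^{\sigma/m}\sum_{i,j}a_{ij}(x,t)\,u_{x_ix_j}+f(x,t),
\end{equation}
with $f$ bounded and $(a_{ij})$ bounded and uniformly positive definite. It contains the dual porous medium equation $u_t=|\Delta u|^{m-1}\Delta u$ (see \cite{BHV}), as well as the equations $u_t=\Delta_pu$ and $|u_t|^{p-2}u_t=\Delta_pu$ for every $p>1$.

When $m=1$ and $\sigma=0$, the H\"older continuity of solutions is the theorem of Krylov and Safonov \cite{KS} (see Wang \cite{Wa} for viscosity solutions). Arya and Julin \cite{AJ} extended it, together with the Harnack inequality, to $m=1$ and $\sigma>0$. The results of Imbert, Jin, Silvestre \cite{IJS}, Lee, Lee, Yun \cite{LLY} and Hynd, Lindgren \cite{HL} give more regularity, but do not allow rough coefficients. Daskalopoulos and Savin \cite{DS} allow a rough coefficient in front of a power of $\det D^2u$, for convex solutions. For equations in divergence form, DiBenedetto's theory \cite{DB,DGV} covers the degenerate and the singular $p$-Laplacian with measurable coefficients.

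To our knowledge it has remained open whether the Krylov--Safonov theorem holds when the equation is not of linear growth in the Hessian, that is, when $m\neq1$. Nor do we know of a proof in the singular case $m=1$, $-1<\sigma<0$. We show that it holds in the whole range (\ref{Hyp0}). Throughout the paper we set
$$
\kappa=m+\sigma>0,\qquad b=2m+\sigma,\qquad q=b/\kappa>1,\qquad k=1+\max\{2,q\},
$$
and a constant is called {\it universal} if it depends only on $N,m,\sigma,\lambda,\Lambda$.

\begin{Theorem}\label{main}
There is a universal $\alpha\in(0,1)$ and, for any $M>0$, a constant $K=K(M,N,m,\sigma,\lambda,\Lambda)$ such that, if $\mu\leq M$ and $u$ is a solution in $B_1\times(-1,0)$ with $|u|\leq M$, then
$$
|u(x_0,t_0)-u(x_1,t_1)|\leq K\left(|x_0-x_1|+|t_0-t_1|\right)^\alpha
$$
for all $(x_0,t_0)$ and $(x_1,t_1)$ in $B_{1/2}\times(-1/2,0)$.
\end{Theorem}

\begin{Theorem}\label{Harnack}
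Assume that $\kappa\geq1$ and $\mu=0$. There are universal constants $R_*,T_*,K_*$ with the following property. Let $\ell,r>0$ and $h=r^b\ell^{1-\kappa}$. If $u$ is a nonnegative solution in $\overline B_{R_*r}(x_0)\times[t_0-h,t_0+T_*h]$ and $u(x_0,t_0)=\ell$, then
$$
u(x_0,t_0)\leq K_*\min_{\overline B_r(x_0)}u(\cdot,t_0+T_*h).
$$
\end{Theorem}

We prove no Harnack inequality for $\kappa<1$. Some restriction is needed there, since the inequality fails for the $p$-Laplacian in the subcritical range \cite{DGV}.

The equation enters the proofs only through (\ref{Hyp1}). We call a continuous function $u$ a {\it supersolution} if
\begin{itemize}
\item[(i)] $a\geq\Pm(p,X)-\mu$ for every parabolic subjet $(a,p,X)$ of $u$ (see \cite{CIL}) with $p\neq0$;
\item[(ii)] $h'(t_0)\geq-\mu$ whenever $h\in C^1$, $A\geq 0$ and $u(x,t)-h(t)+A|x-x_0|^k$ has a local minimum at $(x_0,t_0)$.
\end{itemize}
A {\it solution} is a function $u$ such that $u$ and $-u$ are supersolutions. In a closed cylinder we ask for continuity up to the boundary and for these conditions in the interior. If $\sigma\geq0$ and $F$ is continuous, every viscosity solution of (\ref{Eq}) is a solution in this sense. If $\sigma<0$, condition (ii) treats vanishing gradients as in Ohnuma and Sato \cite{OS}.

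We will use two invariances. If $u$ is a supersolution, then $u+\mu t$ is a supersolution with $\mu$ replaced by $0$. Moreover, for $r,\ell>0$, the function
\begin{equation}\label{Scale}
(x,t)\mapsto\ell^{-1}u(x_0+rx,\,t_0+r^b\ell^{1-\kappa}t)
\end{equation}
is a supersolution with $\mu$ replaced by $\mu r^b\ell^{-\kappa}$.

The difficulty is that the natural time scale in (\ref{Scale}) changes with the level $\ell$, which prevents a direct iteration of the classical covering argument. We only compare two consecutive levels at a time, and then select one good level by counting, as in De Giorgi's method. Section 2 carries this out and shows that positivity in measure spreads to pointwise positivity. Section 3 derives the two theorems. The basic measure estimate is proved in the Appendix.

\section{Estimate of the level sets of supersolutions}

In this section $\mu=0$. Its main result is Lemma \ref{Expansion}. We start with a barrier of Barenblatt type.

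\begin{Lemma}\label{Barrier}
There are universal constants $\gamma>0$ and $\theta_0\in(0,1)$ with the following property. Let $A>0$, $0<\rho_1<\rho_2$ and
\begin{equation}\label{Duration}
t_2-t_1=\int_{\rho_1}^{\rho_2}(A\rho^{-\gamma})^{1-\kappa}\rho^{b-1}d\rho.
\end{equation}
If $u$ is a nonnegative supersolution in $\overline B_{\rho_2}(x_0)\times[t_1,t_2]$ and $u(\cdot,t_1)\geq A\rho_1^{-\gamma}$ in $B_{\rho_1}(x_0)$, then
$$
u(\cdot,t_2)\geq\theta_0A\rho_2^{-\gamma}\qquad\mbox{in }\overline B_{\rho_2/2}(x_0).
$$
\end{Lemma}

{\bf Proof of Lemma \ref{Barrier} : } Take $x_0=0$. Let $\Theta(s)=(1-s^k)_+^q$ and, for $s\in(0,1)$, let $P(s)$ be the value of $\Pm$ on the gradient and the Hessian of $x\mapsto\Theta(|x|)$ at $|x|=s$. The radial eigenvalue of this Hessian is $\Theta''(s)$ and the tangential ones are $\Theta'(s)/s$.

As $s\to0$ we have $|P(s)|\leq Cs^{\sigma(k-1)+m(k-2)}=Cs^{k\kappa-b}$, which is bounded since $k>q$. As $s\to1$, $-\Theta'$ and $\Theta''$ are equivalent to positive multiples of $(1-s)^{q-1}$ and $(1-s)^{q-2}$. Since
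\begin{equation}\label{Exponent}
\sigma(q-1)+m(q-2)=0,
\end{equation}
$P(s)$ has a positive limit, while $\Theta'(s)\to0$. Hence $-s\Theta'\leq P$ on some interval $[s_0,1)$. On $(0,s_0]$ the function $\Theta$ is bounded away from $0$, and $P$ and $s\Theta'$ are bounded. So, for a large universal $\gamma$,
\begin{equation}\label{Profile}
-\gamma\Theta(s)-s\Theta'(s)\leq P(s)\qquad\forall s\in(0,1).
\end{equation}

Let $\rho(t)$ solve $\rho'=(A\rho^{-\gamma})^{\kappa-1}\rho^{1-b}$ with $\rho(t_1)=\rho_1$. By (\ref{Duration}), $\rho(t_2)=\rho_2$. Set $a(t)=A\rho(t)^{-\gamma}$ and $\psi(x,t)=a(t)\Theta(|x|/\rho(t))$. When $s=|x|/\rho(t)\in(0,1)$, (\ref{Profile}) gives
$$
\psi_t=a^\kappa\rho^{-b}\left(-\gamma\Theta(s)-s\Theta'(s)\right)\leq a^\kappa\rho^{-b}P(s)=\Pm(D\psi,D^2\psi).
$$

Suppose that $u<\psi$ somewhere. Then, for small $\varepsilon>0$, the function $u-\psi+\varepsilon/(t_2-t)$ has a negative minimum at some point $(x,t)$. We have $t_1<t<t_2$, and $|x|<\rho(t)$ because $u\geq0$. If $x\neq0$, this contradicts (i). If $x=0$, it contradicts (ii), since $\psi(x,t)\geq a(t)-C|x|^k$ with equality at $x=0$, and $a'<0$. Thus $u\geq\psi$, and we take $\theta_0=\Theta(1/2)$.
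\QED

The next lemma replaces the Alexandrov--Bakelman--Pucci estimate. Its proof is postponed to the Appendix.

\begin{Lemma}\label{Measure}
There are universal constants $R_0,L_0>1$ and $c_0>0$ such that, if $u$ is a nonnegative supersolution in $\overline B_{R_0}\times[-1,0]$ with $u(0,0)\leq1$, then
$$
\left|\{u\leq L_0\}\cap\left(B_{R_0}\times(-1,0)\right)\right|\geq c_0.
$$
\end{Lemma}

We now compare two consecutive levels. The use of forward paraboloids in the covering goes back, for uniformly parabolic equations, to Y.~Wang \cite{YW}. Let
$$
\rho_0=2^{-1-1/b},\qquad A_0=2^{\gamma+1}/\theta_0,\qquad \tau_0=2\int_{\rho_0}^2(A_0\rho^{-\gamma})^{1-\kappa}\rho^{b-1}d\rho.
$$
For $z=(x,t)$ and $\ell,r>0$ we define
$$
\begin{array}{l}
\Pi_\ell(z,r)=\left\{(y,s)\;:\;\tau_0\ell^{1-\kappa}|y-x|^b\leq s-t\leq\tau_0\ell^{1-\kappa}r^b\right\},\\[2mm]
C_\ell(z,r)=\overline B_{2r}(x)\times[t,\,t+\tau_0\ell^{1-\kappa}r^b].
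\end{array}
$$
The {\it top} of $\Pi_\ell(z,r)$ is the set $\overline B_r(x)\times\{t+\tau_0\ell^{1-\kappa}r^b\}$.

\begin{Lemma}\label{Covering}
There are universal constants $L>1$ and $C_*$ with the following property. Let $u$ be a nonnegative supersolution in a compact cylinder $\Omega$ and let $\ell>0$. Let $D_\ell$ be the set of points $z\in\Omega$ such that $u(z)>\ell$ and such that, for some $r>0$,
$$
C_\ell(z,r)\subset\Omega\qquad\mbox{and}\qquad\min_{\Pi_\ell(z,r)}u\leq\ell.
$$
Then the outer measure of $D_\ell$ satisfies
$$
|D_\ell|\leq C_*\left|\{\ell<u\leq L\ell\}\cap\Omega\right|.
$$
\end{Lemma}

{\bf Proof of Lemma \ref{Covering} : } For $z\in D_\ell$ let $r(z)$ be the smallest $r$ as in the statement. It is positive because $u(z)>\ell$. By minimality, $u\leq\ell$ at some point of the top of $\Pi_\ell(z,r(z))$, and $u>\ell$ in the interior of this set. We claim that, for some universal $L$ and $c>0$,
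\begin{equation}\label{Density}
\left|\{\ell<u\leq L\ell\}\cap C_\ell(z,r(z))\right|\geq c\,|C_\ell(z,r(z))|.
\end{equation}

By (\ref{Scale}) we can assume that $z=(0,0)$ and $\ell=r(z)=1$. Let $A_1=A_0\rho_0^{-\gamma}$. If we had $u(\cdot,\tau_0/2)\geq A_1$ in $B_{\rho_0}$, Lemma \ref{Barrier} would give $u(\cdot,\tau_0)\geq2$ in $\overline B_1$, which is false. So $u(x_1,\tau_0/2)\leq A_1$ for some $x_1\in B_{\rho_0}$.

Since $\rho_0^b<1/2$, the compact set $\overline B_{\rho_0}\times\{\tau_0/2\}$ lies in the interior of $\Pi_1(z,1)$. For a small universal $r_1$, so does the cylinder
$$
\overline B_{R_0r_1}(x_1)\times[\tau_0/2-r_1^bA_1^{1-\kappa},\,\tau_0/2].
$$
By Lemma \ref{Measure} and (\ref{Scale}), we have $u\leq L_0A_1$ on a subset of this cylinder of measure at least $c_0r_1^{N+b}A_1^{1-\kappa}$. This proves (\ref{Density}) with $L=L_0A_1$.

The radii $r(z)$ are bounded. Vitali's selection gives points $z_i\in D_\ell$ such that the cylinders $C_i=C_\ell(z_i,r(z_i))$ are disjoint and each $C_\ell(z,r(z))$ meets some $C_i$ with $r(z)\leq2r(z_i)$. Then $z$ belongs to a fixed enlargement of $C_i$, whose measure is a universal multiple of $|C_i|$. Summing (\ref{Density}) over $i$ gives the result.
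\QED

Lemmas \ref{Barrier} and \ref{Covering} together yield an expansion of positivity, in the terminology of \cite{DGV}.

\begin{Lemma}\label{Expansion}
There are universal constants $R>1$, $T>0$ and $\theta\in(0,1)$ with the following property. Let $u$ be a nonnegative supersolution in $\Omega=\overline B_R\times[-4T,0]$ and let $Q^-=B_1\times(-4T,-3T)$. If
$$
|\{u\geq1/2\}\cap Q^-|\geq|Q^-|/2,
$$
then $u\geq\theta$ in $\overline B_1\times[-T,0]$.
\end{Lemma}

{\bf Proof of Lemma \ref{Expansion} : } The constants are chosen in the following order. Let
$$
I(\rho)=\int_1^\rho s^{b-1+\gamma(\kappa-1)}ds,\qquad T_0=\max\{\tau_0,\;4^b/b,\;I(4)\}.
$$
If $\kappa\geq1$, then $I$ is unbounded, and we define $R>5$ by $I(R-1)=4T_0$. If $\kappa<1$, we set $R=5+2(4T_0/\tau_0)^{1/b}$. Next we fix an integer $J>8C_*R^N$ and we set
$$
\ell_j=\frac12L^{j-J}\quad(0\leq j\leq J),\qquad T=T_0\,\ell_0^{1-\kappa}.
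$$
The important point is that the ratio $|\Omega|/|Q^-|=4R^N$ does not depend on $J$.

The $J$ sets $\{\ell_j<u\leq\ell_{j+1}\}$ are disjoint. So, by Lemma \ref{Covering}, there is some $j<J$ with
$$
|D_{\ell_j}|\leq C_*|\Omega|/J<|Q^-|/2.
$$
As $\ell_j<1/2$, we can find $z=(x,t)\in Q^-$ such that $u(z)>\ell_j$ and $z\notin D_{\ell_j}$. Therefore
\begin{equation}\label{Free}
u>\ell_0\quad\mbox{in }\Pi_{\ell_j}(z,r)\qquad\mbox{whenever }C_{\ell_j}(z,r)\subset\Omega.
\end{equation}
Fix $t_2\in[-T,0]$. It is enough to bound $u(\cdot,t_2)$ from below in $\overline B_2(x)$, which contains $\overline B_1$.

Assume first that $\kappa\geq1$. Then $\tau_0\ell_j^{1-\kappa}\leq T$, so (\ref{Free}) applies with $r=1$. It gives $u(\cdot,t_1)>\ell_0$ in $B_1(x)$ for some $t_1\in(-4T,-2T)$. Define $\rho_2$ by $\ell_0^{1-\kappa}I(\rho_2)=t_2-t_1$. Since $t_2-t_1\in[T,4T]$, we have $T_0\leq I(\rho_2)\leq4T_0$, whence $4\leq\rho_2\leq R-1$. Lemma \ref{Barrier} with $A=\ell_0$ and $\rho_1=1$ gives
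$$
u(\cdot,t_2)\geq\theta_0\ell_0R^{-\gamma}\qquad\mbox{in }\overline B_2(x).
$$

Assume now that $\kappa<1$. Choose $r$ such that $\tau_0\ell_j^{1-\kappa}r^b=-t$. Then $r^b\leq4T_0/\tau_0$, so (\ref{Free}) applies. Let $\rho_1=\min\{1,(T/\tau_0)^{1/b}\}$. Since $\ell_j\leq1$ and $t<-3T$, the set $\Pi_{\ell_j}(z,r)$ contains $B_{\rho_1}(x)\times[-2T,0]$. We use Lemma \ref{Barrier} with $A=\ell_0\rho_1^\gamma$ and $\rho_2=4$. The integral in (\ref{Duration}) is at most $\ell_0^{1-\kappa}4^b/b\leq T$, so the corresponding time $t_1$ belongs to $[-2T,0]$. We obtain
$$
u(\cdot,t_2)\geq\theta_0\ell_0(\rho_1/4)^\gamma\qquad\mbox{in }\overline B_2(x).
$$
In both cases the lower bound is universal.
\QED

\section{Regularity of the solutions}

Theorems \ref{main} and \ref{Harnack} now follow by intrinsic scaling, along the lines of \cite{DB}.\\

{\bf H\"older continuity : } Let $\xi=1-\theta/2$. Fix a universal $\nu\in(0,1)$ such that
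\begin{equation}\label{Nu}
R\nu\leq1,\qquad4\nu^b\xi^{1-\kappa}\leq1,\qquad\nu^b\leq\xi^\kappa.
\end{equation}
Let $(x_0,t_0)\in B_{1/2}\times(-1/2,0)$. For $n\geq0$ we set $\omega_n=2M\xi^n$, $r_n=r_0\nu^n$ and
$$
Q_n=\overline B_{Rr_n}(x_0)\times[t_0-4Tr_n^b\omega_n^{1-\kappa},\,t_0].
$$
Here $r_0$ depends only on $M$ and on universal constants. It is taken so small that $Q_0\subset B_1\times(-1,0)$ and $Mr_0^b\omega_0^{-\kappa}\leq\theta/(8T)$. By (\ref{Nu}) the cylinders $Q_n$ are nested and
$$
\mu_n:=\mu\,r_n^b\,\omega_n^{-\kappa}\leq\frac{\theta}{8T}\qquad\forall n\geq0.
$$

We show by induction that the oscillation of $u$ on $Q_n$ is at most $\omega_n$. This is clear for $n=0$. If it holds for $n$, the function
$$
v(x,t)=\omega_n^{-1}\Big(u(x_0+r_nx,\,t_0+r_n^b\omega_n^{1-\kappa}t)-\min_{Q_n}u\Big)
$$
takes its values in $[0,1]$ on $\Omega=\overline B_R\times[-4T,0]$. Both $v$ and $1-v$ are supersolutions there, with constant $\mu_n$. One of them, say $w$, is at least $1/2$ on at least half of $Q^-$. Lemma \ref{Expansion} applies to $w+\mu_n(t+4T)$ and gives
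$$
w\geq\theta-4T\mu_n\geq\theta/2\qquad\mbox{in }\overline B_1\times[-T,0].
$$
So the oscillation of $u$ is at most $\xi\omega_n=\omega_{n+1}$ on $\overline B_{r_n}(x_0)\times[t_0-Tr_n^b\omega_n^{1-\kappa},t_0]$. By (\ref{Nu}), this set contains $Q_{n+1}$.

Let $\nu_1=\min\{\nu,\nu^b\xi^{1-\kappa}\}\leq1/4$. For some $c>0$ with the same dependence as $r_0$, the cylinder $Q_n$ contains every point $(x_1,t_1)$ such that $t_1\leq t_0$ and $|x_1-x_0|+|t_1-t_0|\leq c\nu_1^n$. Theorem \ref{main} follows with $\alpha=\log\xi/\log\nu_1$.
\vspace{3mm}

{\bf Harnack inequality : } By (\ref{Scale}) we can assume that $(x_0,t_0)=(0,0)$ and $\ell=r=1$. For $s\in[0,1]$ let $E_s=\overline B_s\times[-s,0]$. The continuous function $s\mapsto(1-s)^\gamma\max_{E_s}u$ equals $1$ at $s=0$ and $0$ at $s=1$. Let $s$ be the largest point where it equals $1$. Choose $(x_1,t_1)\in E_s$ with
$$
u(x_1,t_1)=\ell_1:=(1-s)^{-\gamma}\geq1,
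$$
and let $r_1=(1-s)/2$. By the choice of $s$, we have $u\leq2^\gamma\ell_1$ in $E_{s+r_1}$. Since $\kappa\geq1$ and $b=\kappa+m>1$, this set contains $\overline B_{r_1}(x_1)\times[t_1-r_1^b\ell_1^{1-\kappa},t_1]$.

We rescale the latter cylinder by (\ref{Scale}) and apply Theorem \ref{main} with $M=2^\gamma$. This gives a universal $c\in(0,1/2)$ such that
$$
u(\cdot,t_1)\geq\ell_1/2=A\rho_1^{-\gamma}\quad\mbox{in }B_{\rho_1}(x_1),\qquad\mbox{where }\rho_1=cr_1,\quad A=\frac12\Big(\frac c2\Big)^\gamma.
$$
Note that $A$ is universal. The function
$$
H(\rho)=A^{1-\kappa}\int_0^\rho\zeta^{b-1+\gamma(\kappa-1)}d\zeta
$$
is finite, increasing and unbounded. Set $T_*=H(4)$ and define $R_*$ by $H(R_*-1)=2T_*+1$. Let $\rho_2$ satisfy $H(\rho_2)-H(\rho_1)=T_*-t_1$. As $\rho_1\leq1$ and $t_1\in[-1,0]$, we have $4\leq\rho_2\leq R_*-1$. Lemma \ref{Barrier} then gives $u(\cdot,T_*)\geq\theta_0AR_*^{-\gamma}$ in $\overline B_2(x_1)\supset\overline B_1$, which proves Theorem \ref{Harnack}.
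\QED

\section{Appendix : proof of Lemma \ref{Measure}}

We slide test functions from below and measure the contact set, following Cabr\'e \cite{Ca} and Savin \cite{Sa}. The profile is $\Phi(z)=|z|^q$, which for $m=1$ is the one used in \cite{AJ}. We work on each time slice separately, with the envelope
$$
g(y,t)=\min_{x\in\overline B_{R_0}}\left\{u(x,t)+\Phi(x-y)\right\},\qquad(y,t)\in B_1\times[-1,0].
$$
We need the following theorem of Krylov \cite[Appendix 2, Theorem 1]{Kr}. If a function $f(y,t)$ is convex in $y$ and nonincreasing in $t$, then at almost every point there are $a,p,Y$ such that
\begin{equation}\label{Taylor}
f(y+\eta,t+s)=f(y,t)+as+p\cdot\eta+\frac12Y\eta\cdot\eta+o(|s|+|\eta|^2).
\end{equation}

There are three steps. We first bound $g_t$ from below, which gives an upper bound on a large set. On this set the map sending $y$ to the minimizer $x$ turns out to be injective, with Jacobian bounded from below. The area formula then concludes the proof.\\

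{\bf A one-sided bound in time : } For $\varepsilon>0$ let $\Phi_\varepsilon(z)=|z|^k(\varepsilon+|z|)^{q-k}$. Then $\Phi_\varepsilon\leq\Phi$, and $\Phi_\varepsilon\to\Phi$ locally uniformly as $\varepsilon\to0$. For $z\neq0$,
$$
q\,\frac{\Phi_\varepsilon}{|z|}\leq|D\Phi_\varepsilon|\leq k\,\frac{\Phi_\varepsilon}{|z|},\qquad|D^2\Phi_\varepsilon|\leq C\,\frac{\Phi_\varepsilon}{|z|^2},
$$
with $C$ universal. Since $\Phi_\varepsilon^\kappa|z|^{-b}\leq1$, there is a universal $C_0>0$ such that
\begin{equation}\label{C0}
\Pm(-D\Phi_\varepsilon,-D^2\Phi_\varepsilon)\geq-C_0\qquad\mbox{for }z\neq0.
\end{equation}
We set $L_0=C_0+3$ and $R_0=2+L_0^{1/q}$.

Fix $y\in B_1$. Let $g_\varepsilon$ be defined as $g$, with $\Phi_\varepsilon$ in place of $\Phi$, and let $w(t)=\min\{g_\varepsilon(y,t),L_0\}$. Suppose that $h\in C^1$ and that $w-h$ has a local minimum at $t\in(-1,0)$. We claim that $h'(t)\geq-C_0$ if $\varepsilon$ is small.

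If $w(t)=L_0$, then $h$ has a local maximum at $t$ and $h'(t)=0$. Otherwise let $x$ be a minimizer for $g_\varepsilon(y,t)$. Then $x\in B_{R_0}$, because $\Phi_\varepsilon(\cdot-y)>L_0$ on $\partial B_{R_0}$ for small $\varepsilon$. Moreover $u+\Phi_\varepsilon(\cdot-y)-h$ has a local minimum at $(x,t)$. If $x\neq y$, the claim follows from (i) and (\ref{C0}). If $x=y$, it follows from (ii), since $\Phi_\varepsilon(z)\leq\varepsilon^{q-k}|z|^k$.

Thus $w(t)+C_0t$ is nondecreasing. Letting $\varepsilon\to0$, the same holds for $\min\{g(y,t),L_0\}+C_0t$. Now $g(y,0)\leq u(0,0)+\Phi(y)\leq2$, so that
$$
0\leq g\leq2+C_0<L_0\qquad\mbox{and}\qquad t\mapsto g(y,t)+C_0t\ \mbox{ is nondecreasing.}
$$
In particular every minimizer $x$ for $g(y,t)$ satisfies
\begin{equation}\label{Contact}
x\in B_{R_0}\qquad\mbox{and}\qquad u(x,t)\leq L_0.
\end{equation}
Also $g_t+C_0\geq0$ and $\int_{-1}^0(g_t+C_0)\,dt\leq L_0$ for each $y$. Hence $g_t$ exists and is at most $2L_0$ on at least half of $B_1\times(-1,0)$.\\

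{\bf The contact map : } Let ${\cal O}$ be the open subset of $B_1\times(-1,0)$ where $g<u$. In the rest of $B_1\times(-1,0)$ we have $u=g\leq L_0$. So we can assume that ${\cal O}$ fills at least three quarters of $B_1\times(-1,0)$, since otherwise the lemma holds.

Near a point of ${\cal O}$ the minimizers $x$ stay away from $y$. There $g$ is semiconcave in $y$, uniformly in $t$, and Krylov's theorem applies to $A|y|^2-g-C_0t$ for large $A$. Let $G$ be the set of points of ${\cal O}$ at which $g$ has an expansion (\ref{Taylor}) with $a\leq2L_0$. We have shown that $|G|\geq|B_1|/4$.

Let $(y,t)\in G$, let $(a,p,Y)$ be the coefficients of the expansion, let $x$ be a minimizer and let $z=x-y\neq0$. The function $u(x,t)+\Phi(x-\cdot)$ touches $g(\cdot,t)$ from above at $y$, so $p=-D\Phi(z)\neq0$. As $D\Phi$ is a bijection of $\R^N$, the minimizer is unique and is given by
$$
x={\cal T}_t(y):=y+(D\Phi)^{-1}\left(-Dg(y,t)\right).
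$$
Let $W=D^2\Phi(z)$ and $\omega=|z|^{q-2}$. Then $c_1\omega I\leq W\leq C_1\omega I$ with $c_1,C_1>0$ universal. We claim that, for some universal $\beta>0$,
\begin{equation}\label{Jac}
W-Y\geq\frac{\omega}{\beta}\,I.
\end{equation}

{\it Proof of (\ref{Jac}) : } For any matrix $B$ and any small $(\zeta,s)$, the definition of $g$ gives
$$
u(x+\zeta,t+s)\geq g(y+B\zeta,t+s)-\Phi(z+\zeta-B\zeta),
$$
with equality at $(\zeta,s)=(0,0)$. Expanding the right-hand side, we see that $(a,p,X)$ is a subjet of $u$ at $(x,t)$, where
\begin{equation}\label{Jet}
X\zeta\cdot\zeta=-W\zeta\cdot\zeta+2W\zeta\cdot B\zeta-(W-Y)B\zeta\cdot B\zeta.
\end{equation}
Suppose that $W-Y$ has a unit eigenvector $e$ with eigenvalue $\delta\omega$, where $\delta\leq1/\beta$. Taking $B\zeta=\beta\omega^{-1}(We\cdot\zeta)\,e$ we get
$$
X=-W+(2\beta-\delta\beta^2)\,\omega^{-1}\,We\otimes We\;\geq\;-W+\beta\omega^{-1}\,We\otimes We.
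$$
So $X^-\leq C_1\omega$ and $X^+\geq(\beta c_1^2-C_1)\omega$. By (\ref{Exponent}), $|p|^\sigma\omega^m=q^\sigma$. Condition (i) then yields
$$
2L_0\geq a\geq q^\sigma\left(\lambda(\beta c_1^2-C_1)_+^m-\Lambda C_1^m\right),
$$
which is false for a large universal $\beta$. This proves (\ref{Jac}).

Let us check that ${\cal T}_t$ is injective on $G_t=\{y:(y,t)\in G\}$. Suppose that two distinct points of $G_t$ have the same image $x$. By (\ref{Jet}) with $B=0$, $u$ has two subjets $(a_i,p_i,X_i)$ at $(x,t)$, and $n=p_1-p_2\neq0$. Let $\pi_i(\zeta,s)=a_is+p_i\cdot\zeta+\frac12X_i\zeta\cdot\zeta$. Fix $\vartheta\in(0,1)$ such that $\vartheta p_1+(1-\vartheta)p_2\neq0$. For any $A>0$ we have, near the origin,
$$
\max\{\pi_1,\pi_2\}\geq\vartheta\pi_1+(1-\vartheta)\pi_2+\frac A2(\pi_1-\pi_2)^2,
$$
and $(\pi_1-\pi_2)^2=(n\cdot\zeta)^2+o(|s|+|\zeta|^2)$. Hence
$$
\vartheta(a_1,p_1,X_1)+(1-\vartheta)(a_2,p_2,X_2)+(0,0,A\,n\otimes n)
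$$
is a subjet of $u$ at $(x,t)$. For large $A$ this contradicts (i).\\

{\bf Conclusion : } By Alexandrov's theorem, $Dg(\cdot,t)$ is differentiable, relative to its domain, at almost every point of $G_t$, with derivative $Y$. At such a point the derivative of ${\cal T}_t$ is $W^{-1}(W-Y)$, and by (\ref{Jac}) its determinant is at least $(\beta C_1)^{-N}$. Up to a null set, $G_t$ is a countable union of measurable sets on which ${\cal T}_t$ is Lipschitz continuous \cite[3.1.8]{Fe}. The area formula \cite[3.2.5]{Fe}, the injectivity of ${\cal T}_t$ and (\ref{Contact}) give
$$
\left|\{x\in B_{R_0}\;:\;u(x,t)\leq L_0\}\right|\geq(\beta C_1)^{-N}|G_t|
$$
for almost every $t$. Integrating in $t$ proves the lemma with $c_0=\min\{1,(\beta C_1)^{-N}\}\,|B_1|/4$.
\QED

\end{document}
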